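# Disjoint Paths in Planar Graphs with Sources on One Face

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given an $n$-vertex planar graph and a set of source–sink pairs, the node-disjoint paths problem asks to connect as many pairs as possible by vertex-disjoint paths. We study the case where the sources lie on one face and the sinks lie anywhere. Chuzhoy, Kim and Nimavat (STOC 2017) proved that this case is hard to approximate within $2^{\Omega(\sqrt{\log n})}$.

We give a randomized polynomial-time $2^{O(\sqrt{\log n\log\log n})}$-approximation algorithm. The best previous ratio for this case was $\tilde O(n^{9/19})$, due to Chuzhoy, Kim and Li (STOC 2016). A subpolynomial ratio was known for complete grids and walls, but not for their subgraphs, where the hardness result applies. Our result determines the approximability of the problem to be $2^{(\log n)^{1/2+o(1)}}$, unless NP has randomized quasi-polynomial-time algorithms.

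## 1 Introduction

Many layout tasks require disjoint connections from the boundary of a region to prescribed points inside it. Wires must reach the pins of a chip from its border, and leaders must reach the features of a diagram from labels in its margin. When the region has obstacles, it may be impossible to make every connection, and one tries to make as many as possible.

The standard model is the *node-disjoint paths* problem (NDP). The input is an undirected graph and a set of *demands*, where demand $i$ has a *source* $s_i$ and a *sink* $t_i$. Sources and sinks are called *terminals*. A set of demands is *routable* if there are vertex-disjoint paths joining each of its sources to the corresponding sink. The goal is to route as many demands as possible. We consider planar graphs in which all sources lie on one face.

**Related Work:** NDP is solvable in polynomial time for a fixed number of demands [15], and a greedy algorithm gives an $O(\sqrt n)$-approximation in general [13]. Chuzhoy and Kim [4] obtained the ratio $\tilde O(n^{1/4})$ for grids. Chuzhoy, Kim and Li [5] obtained $\tilde O(n^{9/19})$ for planar graphs. As far as we know, no better ratio has been published for planar graphs with the sources on one face. The multicommodity flow relaxation has integrality gap $\Omega(\sqrt n)$ already in this case.

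Chuzhoy, Kim and Nimavat [6] showed that NDP has no $2^{c\sqrt{\log n}}$-approximation, for some $c>0$, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log n)})$. Their instances are subgraphs of grids with all sources on the outer face. They later gave a $2^{O(\sqrt{\log n}\,\log\log n)}$-approximation for complete grids and walls with sources on the boundary [8]. As they point out, the two results do not meet, since the algorithm needs a complete grid and the hardness proof needs holes. With unrestricted sources, the problem is $2^{\Omega(\log^{1-\varepsilon}n)}$-hard to approximate even in grids [7].

Bose et al. [2] solved several geometric problems of a similar kind. They discretize a boundary labeling problem into polynomially many candidate leaders. The candidates are attached to the boundary, so their conflicts form an outerstring graph, in which a maximum-weight independent set can be found by the algorithm of Keil et al. [12].

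**Our Contributions:** We give a $2^{O(\sqrt{\log n\log\log n})}$-approximation for all planar graphs with sources on one face, with no restriction on degrees or face sizes. This matches the lower bound of [6] up to a factor $O(\sqrt{\log\log n})$ in the exponent. The proof has two parts.

- We give counting conditions on the orders of the sources and sinks that characterize routable sets, up to the approximation factor.
- We find a large set satisfying these conditions by discretizing bundles of paths. There are polynomially many candidate bundles, and their crossing conflicts form outerstring graphs, as do those of the candidate leaders of Bose et al. [2]. A linear program combines independent sets of these graphs with the capacity constraints.

Several ideas are borrowed. Selecting demands by a linear program and routing them separately is the strategy of [8], and our condition (A3) is related to the shadow property used there. Our spanning tree is built in the manner of Alon et al. [1]. Encoding curves by group words is due to Schrijver [16]. The final removal of congestion uses the Clarkson–Shor method [9], as applied to touching strings by Fox and Pach (see [10], and [3] for related results). Our top-down rounding follows Garg et al. [11].

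## 2 Computing Disjoint Paths from One Face

This section decomposes the instance and states the algorithm. Its two main steps are analyzed in Sections 3 and 4.

### 2.1 Technical Background

**Lemma 1.** *An $\alpha$-approximation for 2-connected instances gives a $3\alpha$-approximation for all instances.*

*Proof.* The sources can be drawn on one face exactly when adding a vertex adjacent to all of them preserves planarity. This property survives deletions and contractions. We treat components separately, and solve a component consisting of one block directly. Otherwise, let $J$ be a leaf block with cut vertex $v$.

**Case 1 (no demand has both terminals in $J-v$):** Contract $J$ into $v$ and recurse. Every solution path that meets $J-v$ contains $v$, so the optimum does not decrease. A solution of the new instance is converted back by extending at most one path from $v$ into $J$.

**Case 2 (otherwise):** Run the given algorithm on $J$ and discard the path through $v$, if any. If no path remains, route one demand in the connected graph $J-v$. This gives $a\ge1$ paths in $J-v$, and the optimum in $J$ is at most $\alpha(a+1)$. Delete $J-v$ and recurse. The optimum drops by at most $\alpha(a+1)+1\le3\alpha a$. ∎

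We may therefore assume that the input is a simple 2-connected plane graph $G_0$, with sources on the outer face and no repeated demand.

We construct a subcubic plane multigraph $G$ as follows. At each source vertex $v$, attach by a single edge a binary tree, drawn in the outer face, with one leaf for each demand starting at $v$. Do the same for the sinks, using any incident face. These leaves are the new terminals. Then replace each vertex $v$ of $G_0$ by a cycle, its *ring*, with one vertex per incident edge. Every set routable in $G_0$ is routable in $G$.

From now on $n$ is a sufficiently large upper bound on the numbers of vertices, edges and faces of $G$. It is polynomial in the original number of vertices. Logarithms are binary. Put
$$r=2^{\lceil\sqrt{\log n\log\log n}\,\rceil},\qquad h=\lceil\log_r n\rceil+1 .$$
We write $a\preceq b$ if $a\le r^{C}b$ for an absolute constant $C$. Note that $(\log n)^{O(h)}\preceq1$.

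Let $H$ be the dual of $G$, and identify each edge with its dual edge. Let $o$ be the vertex of $H$ for the outer face. For a terminal $v$, let $f(v)$ be the face of $G$ incident to $v$. We join $v$ to $f(v)$ by a *stub*, a curve that crosses neither graph. The *inside* of a cycle of $H-o$ is the side not containing $o$. No source is inside such a cycle. We write $B(x,R)$ for the subgraph of $H$ induced by the vertices within distance $R$ of $x$.

**Clusters:** We use the following decomposition.

**Lemma 2 (Miller et al. [14]).** *Given a connected graph with at most $n$ vertices and $0<\theta<1$, one can sample in polynomial time a partition of the vertices, with a spanning tree of each part, such that:*

- *with probability at least $1-n^{-3}$, every tree has diameter $O(\theta^{-1}\log n)$;*
- *a fixed ball of radius $q$ meets more than $j$ parts with probability at most $(2q\theta)^j$.*

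Set $\kappa=4\lceil\log n\rceil$, $q=\kappa r$ and $\theta=1/(16q\log n)$. Choose an integer $D\ge q$ that exceeds the diameter bound, with $D=O(r\log^3n)$. Then $D\preceq1$, and $D^\ell\preceq r^\ell$ for all $\ell\le h$.

Let $H_0=H$. For $\ell<h-1$, apply Lemma 2 to $H_\ell$, resampling until every tree has diameter less than $D$ and every ball of radius $q$ meets at most $\kappa$ parts. A sample is rejected with probability at most $2n^{-3}$. Contract the trees to obtain $H_{\ell+1}$.

A path of length at most $qj$ in $H_\ell$ splits into $j$ subpaths, each in a ball of radius $q$. Its ends are therefore within distance $\kappa j$ in $H_{\ell+1}$. In particular, $H_{h-1}$ has diameter at most $\kappa$. We contract a breadth-first search tree of $H_{h-1}$ to obtain the one-vertex graph $H_h$.

A *level-$\ell$ cluster* is the set of vertices of $H$ contracted to one vertex of $H_\ell$. The contracted edges form a spanning tree $T^*$ of $H$, in which each cluster induces a subtree. The construction gives the following facts.

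- **(C1)** A path of $T^*$ within a level-$\ell$ cluster visits at most $D^{\ell-j}$ level-$j$ clusters, for $j\le\ell$. In particular, it has at most $D^\ell$ vertices.
- **(C2)** Vertices within distance $\kappa r^\ell$ in $H$ are within distance $\kappa$ in $H_\ell$, and within distance $q$ in $H_{\ell-1}$ if $\ell\ge1$.
- **(C3)** For fixed $x$ and $\ell\ge1$, the ball $B(x,\kappa r^\ell)$ lies in one level-$\ell$ cluster with probability at least $1-1/(7\log n)$.

The edges outside $T^*$ form a spanning tree $T$ of $G$. The *fundamental cycle* of $e\in T$ is the cycle of $T^*+e$. Its two sides contain the two components of $T-e$. We say that $e$ *separates* a demand if its terminals lie in different components.

**Zones:** Few paths can enter a region bounded by a short dual cycle, however large the region is. We absorb such regions into the clusters.

A *rim* of a level-$\ell$ cluster $K$ is a cycle of $H[K]-o$ of length at most $D^\ell$. Another level-$\ell$ cluster is *under* $K$ if it lies inside a rim of $K$. Disjoint cycles have nested or disjoint insides. Hence this relation is a partial order, and the clusters above a given cluster form a chain.

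A *level-$\ell$ zone* consists of a maximal cluster, its *top*, and all clusters under it. The zones of one level partition $V(H)$. A rim is still a rim at the next level, so each level-$\ell$ zone lies in a level-$(\ell+1)$ zone. A zone is *outer* if it contains $o$, and it *contains a sink* $t$ if it contains $f(t)$. Let $\mu(e)$ be the least $\ell$ such that both ends of $e$ in $H$ lie in one level-$\ell$ zone.

Finding a shortest cycle around a given point of a plane graph is a minimum cut computation. Thus the zones can be computed in polynomial time.

**Lemma 3.** *Let $Z$ be a level-$\ell$ zone.*

*(a) $Z$ induces a subtree of $T^*$.*

*(b) Among any vertex-disjoint paths of $G$ that start at sources, at most $3D^\ell$ cross a given path of $T^*[Z]$.*

*(c) If $Z$ is not outer, then every vertex of $H$ inside a cycle of $H[Z]$ belongs to $Z$.*

*Proof.* Let $K$ be the top of $Z$. A vertex $y\in Z\setminus K$ lies inside a rim of $K$. The path of $T^*$ from $y$ to $K$ stays inside this rim until it reaches $K$, which proves (a). A path from a source that crosses it must also cross the rim, so at most $D^\ell$ paths do. Every path of $T^*[Z]$ is covered by two such tree paths and one path of $T^*[K]$. Together with (C1), this proves (b).

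For (c), let $y\notin Z$. All fundamental cycles of $H[K]$ are rims, so $y$ is inside none of them. They generate the cycle space of $H[K]$, so $y$ and $o$ lie in the same face of $H[K]$. All of $H[Z]$ avoids that face. Hence $y$ is outside every cycle of $H[Z]$. ∎

Let $R_i(x)$ be the least $R\ge0$ such that $B(x,R)$ contains $o$ or contains a cycle with $t_i$ inside. Call demand $i$ *good* if, for all $\ell\ge1$ and all $x$ with $R_i(x)\le r^\ell$, every edge $e$ at $x$ has $\mu(e)\le\ell$. This can be tested in polynomial time.

**Lemma 4.** *Each demand is good with probability at least $1/2$.*

*Proof.* Only the levels $1\le\ell<h$ matter. Among the cycles of $H-o$ of length at most $3r^\ell$ with $t_i$ inside, fix one, $C_\ell$, with inclusion-maximal inside, if there is any. Fix a vertex $a_\ell$ on it. By (C3), with probability at least $1/2$, each of the balls $B(o,\kappa r^\ell)$ and $B(a_\ell,\kappa r^\ell)$ lies in one level-$\ell$ cluster, for all $\ell$. Assume this happens. Then $C_\ell$ is a rim.

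Let $R_i(x)\le r^\ell$, and let $xy$ be an edge. If $B(x,r^\ell)$ contains $o$ or meets $C_\ell$, then $x$ and $y$ lie in one of these balls, and we are done.

Otherwise $B(x,r^\ell)$ contains a cycle with $t_i$ inside. Some fundamental cycle $C$ of its breadth-first search tree then has $t_i$ inside, and $C$ has length at most $2r^\ell+1$. So $C_\ell$ exists, and the disjoint cycles $C$ and $C_\ell$ are nested. By maximality, $C$ is inside $C_\ell$. The whole ball is then inside $C_\ell$, so $x$ and $y$ lie in one level-$\ell$ zone. ∎

**Groups:** A walk around $T$ visits the terminals in a cyclic order, the *tour order*. It separates a disk containing $T$ from a disk containing $T^*$ and the stubs. Consequently, terminals in disjoint subtrees of $T$ do not interleave in the tour order. Neither do sinks in different zones of one level.

A *group* is a set of demands together with a subtree $T'$ of $T$ and an edge $e_0\in T'$, such that one component of $T'-e_0$ contains all its sources and the other contains all its sinks. Starting from $e_0$, the tour visits the sinks and then the sources. The *sink order* of the demands is the order in which their sinks are visited. The *source order* is the reverse of the order in which their sources are visited. Two demands are *inverted* if these orders disagree on them, that is, if their terminals interleave.

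The *outer level* of demand $i$ in a group is the least $\ell$ such that some edge on the path of $T$ from $e_0$ to $t_i$, including $e_0$, has both dual ends in the outer level-$\ell$ zone. The edge at $t_i$ is a loop at $f(t_i)$. So if the outer level-$\ell$ zone contains $t_i$, the outer level is at most $\ell$.

**Lemma 5.** *In polynomial time, one can partition the demands into $r^{O(1)}$ types, and each type into groups, such that within each type:*

*(a) the subtrees of the groups are vertex-disjoint;*

*(b) all demands of a group have the same outer level;*

*(c) the demands of a group whose sinks lie in a given zone are consecutive in the sink order;*

*(d) a zone containing sinks of two groups contains all sinks of both.*

*Proof.* Since $T$ is subcubic, we can split it recursively at balanced edges, with recursion depth $O(\log n)$. For each demand, record the depth of the split that separates it and which of the two sides contains its source. This gives types and groups satisfying (a). We now refine the types by recording more data, restricting the groups accordingly. Recording the outer level gives (b).

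Cut the tour order at a fixed point to make it linear. This cuts the sinks of each group into at most two parts, and we record the part. The sink order of each group now agrees with the linear order.

Consider any partition of the sinks into non-interleaving sets. For each set, take the smallest dyadic interval of positions containing it. For each of its sinks, record the length of that interval and the half containing the sink. Two sets with the same length have disjoint or equal intervals. In the latter case both sets meet both halves, so their parts in either half must be separated, or the sets would interleave. Hence each set is consecutive among the sinks with a given record. Apply this to the groups and to the zones of every level. This gives (c), and makes each group consecutive.

Finally, for each level, record whether a sink lies in the first, the last, or a middle zone among those that meet its group. A middle zone meets no other group. If the record is "first" or "last", every group of the new type lies in a single zone. This gives (d). The total number of types is $(\log n)^{O(h)}$. ∎

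### 2.2 Algorithm

Consider a group with outer level $\ell^*$. For $\ell<\ell^*$, its *level-$\ell$ classes* are the sets of its demands whose sinks lie in one level-$\ell$ zone. For $\ell\ge\ell^*$, the whole group is one class. The classes are nested intervals of the sink order.

A subset $Y$ of the group is *admissible* if the following hold for $0\le\ell\le h$.

- **(A1)** Each edge $e\in T$ with $\mu(e)\le\ell$ separates at most $r^3D^\ell$ demands of $Y$.
- **(A2)** Each demand of $Y$ is inverted with at most $r^3D^\ell$ demands of $Y$ in its level-$\ell$ class.
- **(A3)** For each level-$\ell$ class $K$, at most $r^3D^\ell$ demands of $Y\setminus K$ lie between the first and last demands of $Y\cap K$ in the source order.

The following two properties are proved in Sections 3 and 4, respectively.

> **Routing:** Let $Y$ be a set of good demands of one type that meets each group in an admissible set. Then $|Y|/r^{O(1)}$ demands can be routed in $G_0$ in polynomial time.
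>
> **Selection:** Given a group, a randomized polynomial-time algorithm finds an admissible subset $Y$ such that $|X|\preceq\mathbb E|Y|$ for every subset $X$ of the group that is routable in $G$.

**Theorem 6.** *NDP in planar graphs with all sources on one face has a randomized polynomial-time algorithm that, with high probability, achieves approximation ratio $2^{O(\sqrt{\log n\log\log n})}$.*

*Proof.* Construct the zones, discard the demands that are not good, and apply Lemma 5. For each type, apply Selection to every group and Routing to the union of the selected sets. Return the best solution.

By Lemma 4, at least half of an optimal solution is good in expectation. Some type contains a $1/r^{O(1)}$ fraction of that part. Hence the expected number of paths is at least $\mathrm{OPT}/r^{O(1)}$. The number of paths never exceeds $\mathrm{OPT}$, so it reaches half of this bound with probability at least $1/r^{O(1)}$. Polynomially many repetitions give high probability. Lemma 1 removes the assumption of 2-connectivity. ∎

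## 3 Routing Property

Fix a nonempty set $Y$ as in the Routing property. We first connect all its demands by disjoint curves that may run along an edge many times. We then spread these curves out and keep a subset that uses disjoint vertices.

Let $\Gamma$ be the group with generators $g_i$, for $i\in Y$, and relations $g_i^2=1$. Each element $w$ has a unique reduced word, in which consecutive letters differ. Its length is $|w|$. The Cayley graph of $\Gamma$ is a tree, with distance $d(u,v)=|u^{-1}v|$.

A *word flow* $\varphi$ assigns an element of $\Gamma$ to each directed edge of $H$, with inverse elements for opposite directions. The word $\varphi(W)$ of a walk $W$ is the product along $W$. We require the word around the face containing a vertex $v$ of $G$ to be conjugate to $g_i$ if $v\in\{s_i,t_i\}$ with $i\in Y$, and to be $1$ otherwise.

By induction on the number of enclosed faces, a cycle with no terminal of $Y$ inside has word $1$. Also, for any $p:V(H)\to\Gamma$, the assignment
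$$\varphi^p(xy)=p(x)^{-1}\varphi(xy)\,p(y)$$
is again a word flow.

**Lemma 7.** *One can compute a word flow in which each edge $e$ has a word of length $\preceq D^{\mu(e)}$.*

*Proof.* We ignore all demands outside $Y$. Consider a group, and number its demands $1,\dots,m$ in the sink order. Let $\Pi_j$ be the product of $g_j,\dots,g_m$ arranged in the source order, with $\Pi_{m+1}=1$. Let $w_j$ be the prefix of $\Pi_j$ before $g_j$.

Give $t_j$ the word $\Pi_j\Pi_{j+1}^{-1}=w_jg_jw_j^{-1}$, and give $s_j$ the word $g_j$. The product of these words in the tour order is $\Pi_1\Pi_1^{-1}=1$. For each $e\in T'$, multiply the words on either side of $e$ in the tour order. The two products are inverse, and we assign them to the two directions of $e$, consistently with the orientation of the tour. Do this for all groups, and give all remaining edges the word $1$. By Lemma 5(a), the result $\varphi$ is a word flow.

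Call $e_0$ and the edges on its source side *source edges*, and call the other edges of $T'$ *sink edges*. The word of a source edge has one letter per separated demand, so its length is $\preceq D^{\mu(e)}$ by (A1). A sink edge with sinks $t_a,\dots,t_b$ beyond it has word $\Pi_a\Pi_{b+1}^{-1}$, up to inversion.

Let $K$ be a level-$\ell$ class. Take the demands that follow $K$ in the sink order and precede all of $K$ in the source order. Let $u_K$ be the product of their letters in the source order. For $j\in K$, we have $w_j=u_Kw'_j$. Each letter of $w'_j$ belongs either to a demand of $K$ inverted with $j$, or to a demand counted in (A3). Thus
$$d(u_K,w_j)=|w'_j|\preceq D^\ell. \tag{1}$$

Now let $e$ be a sink edge with $\mu(e)\le\ell$ whose demands $a,\dots,b$ all lie in $K$. Let $j$ be the last of them in the source order. Both $\Pi_a$ and $\Pi_{b+1}$ start with $u_K$, and the suffix of $\Pi_a$ after $g_j$ is also a suffix of $\Pi_{b+1}$. Cancelling these parts and using (A1) gives
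$$|u_K^{-1}\varphi(e)u_K|\le2|w'_j|+(b-a+1)\preceq D^\ell. \tag{2}$$

Call the group *flat at level $\ell$* if all its demands lie in one level-$\ell$ class $K$. In that case $u_K=1$.

The *markers* are the sinks and the vertex $o$. The *position* of $t_j$ is $w_j$, and the position of $o$ is $1$. Any two markers in a level-$\ell$ zone have positions at distance $\preceq D^\ell$. For two sinks of one group, this follows from (1). In every other case the groups involved are flat, by Lemma 5(d) or by the definition of the outer level. Both positions are then within distance $\preceq D^\ell$ of $1$.

Choose a representative marker for every zone that contains a marker. Let $p(x)$ be the position of the representative of the lowest such zone containing $x$. We show that $\varphi^p$ is the required flow. Let $e=xy$, let $\ell=\mu(e)$, and let $Z$ be the level-$\ell$ zone containing $x$ and $y$.

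If $e\in T$ and $Z$ is not outer, the fundamental cycle of $e$ lies in $H[Z]$. By Lemma 3(c), every terminal inside it is a sink contained in $Z$.

If $Z$ contains a marker with position $\pi$, then $p(x)$ and $p(y)$ are within distance $\preceq D^\ell$ of $\pi$. It then suffices to show $|\pi^{-1}\varphi(e)\pi|\preceq D^\ell$ for one such marker, and we may assume that $\varphi(e)\ne1$.

**Case 1 ($Z$ contains no marker):** Here $p(x)=p(y)$. If $e\in T$, one side of $e$ has no terminals. So $\varphi(e)=1$ in any case, and $\varphi^p(e)=1$.

**Case 2 ($Z$ is outer):** Take $\pi=1$. The bound already holds for a source edge. For a sink edge, the outer level of its group is at most $\ell$. The group is therefore flat, and (2) applies.

**Case 3 (otherwise):** If $e$ is a sink edge, the sinks $t_a,\dots,t_b$ are inside its fundamental cycle, because the other side contains sources. They lie in $Z$, and hence their demands lie in one class. Take $\pi=w_a$ and use (1) and (2). If $e$ is a source edge, all sinks of its group are inside the cycle, so the group is flat. Take $\pi=w_1$. Both $\pi$ and $\varphi(e)$ have length $\preceq D^\ell$. ∎

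**Lemma 8.** *The flow $\varphi$ produced by Lemma 7 satisfies $|\varphi(W)|\preceq|W|$ for every closed walk $W$ starting at $o$.*

*Proof.* Let $R(x)=\min_{i\in Y}R_i(x)$. This function changes by at most one along an edge, and $R(o)=0$. All demands of $Y$ are good and $D^\ell\preceq r^\ell$. Hence every edge $e$ at $x$ satisfies
$$|\varphi(e)|\preceq1+R(x). \tag{3}$$
The ball $B(x,R(x)-1)$ avoids $o$, and none of its cycles has a terminal of $Y$ inside. So every closed walk in this ball has word $1$.

We cut $W$ into consecutive pieces $W'$ with $|\varphi(W')|\preceq|W'|$. Suppose the next piece starts at $x$. If $R(x)<4\kappa$, take one edge and use (3).

Otherwise, choose $\ell$ with $4\kappa D^\ell\le R(x)<4\kappa D^{\ell+1}$. Since $R(x)\le n$, we have $\ell<h$. At least $R(x)$ edges remain before $W$ ends at $o$, so we can let $W'$ consist of the next $r^\ell$ edges.

By (C2), the ends of $W'$ are also joined by a walk $W''$ made of at most $\kappa+1$ paths of $T^*$ within level-$\ell$ clusters and at most $\kappa$ connecting edges. Both walks have length at most $R(x)/2$. Therefore $\varphi(W')=\varphi(W'')$.

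Each connecting edge has a word of length $\preceq D^\ell$, by (3). By (C1), each tree path has at most $D^{\ell-j+1}$ edges with $\mu(e)=j$, and none with $\mu(e)>\ell$. Its word thus has length $\preceq(\ell+1)D^{\ell+1}$. Altogether, $|\varphi(W')|\preceq D^\ell\preceq r^\ell=|W'|$. ∎

The next lemma is a variant of Schrijver's cohomology feasibility method [16]. It allows some slack, and we prove it directly by the classical argument for extending Lipschitz maps into trees.

**Lemma 9.** *Let $c$ be a positive integer such that $|\varphi(W)|\le c|W|$ for every closed walk $W$ starting at $o$. One can find $p$ with $|\varphi^p(e)|\le2c+4$ for all $e$, in time polynomial in $n$, $c$ and $\max_e|\varphi(e)|$.*

*Proof.* Subdivide every loop $e$ into two edges with words $\varphi(e)$ and $1$. The hypothesis still holds, and it suffices to obtain the bound $c+2$ in the new graph.

Let $A(x)$ be the intersection, over all walks $W$ from $o$ to $x$, of the balls of radius $c|W|$ about $\varphi(W)^{-1}$ in the Cayley tree. By hypothesis, these balls intersect pairwise. By the Helly property of subtrees, $A(x)$ is a nonempty finite subtree.

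Let $e=xy$ and $a\in A(x)$. For every walk $W$ from $o$ to $y$, we have $|\varphi(W)\varphi(e)^{-1}a|\le c(|W|+1)$. So the ball of radius $c$ about $\varphi(e)^{-1}a$ meets every ball defining $A(y)$. By the Helly property, it meets $A(y)$. By symmetry, $A(x)$ and $\varphi(e)A(y)$ have Hausdorff distance at most $c$.

If a finite subtree has center $z$ and radius $\rho$, its farthest point from any point $z'$ is at distance $d(z',z)+\rho$. Applying this in both directions shows that the centers of $A(x)$ and $\varphi(e)A(y)$ are within distance $c$. Round the center of each $A(x)$ to a nearest vertex $p^*(x)$. Then $|\varphi^{p^*}(e)|\le c+1$ for every $e$. Moreover, $|p^*(x)|$ is polynomially bounded, since $p^*(x)\in A(x)$.

The algorithm starts with $p\equiv1$. While some edge $e=xy$ has $|\varphi^p(e)|\ge c+3$, it changes $p(x)$ and $p(y)$ so that $a=p(x)$ and $b=\varphi(e)p(y)$ each move one step toward the other.

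Put $a^*=p^*(x)$ and $b^*=\varphi(e)p^*(y)$. If $a$ moves away from $a^*$, then $d(a^*,b)=d(a^*,a)+d(a,b)$, and so $d(b,b^*)\ge d(a,a^*)+2$. The symmetric statement holds for $b$. Thus either both distances decrease, or one increases while the other, which is larger by at least two, decreases. In both cases $\sum_xd(p(x),p^*(x))^2$ decreases. The algorithm therefore stops after polynomially many steps. ∎

**From Words to Curves:** Given a word flow, draw one strand along each edge of $G$ for each letter of its reduced word, in order. At a vertex that is not a terminal of $Y$, the surrounding word cancels completely. The cancellations join strands with equal letters without crossings. They never join two strands of the same edge there, since its word is reduced. At a terminal of demand $i\in Y$, the reduced word has the form $ug_iu^{-1}$. We end the middle strand at the terminal and join the others in pairs around it.

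The curve starting at $s_i$ always carries the letter $g_i$, so it ends at $t_i$. We obtain pairwise disjoint curves $\gamma_i$, for $i\in Y$, where $\gamma_i$ runs along an edge only if $g_i$ occurs in its word.

Many curves may still visit the ring of a high-degree vertex. The next lemma prevents this.

**Lemma 10.** *If $|\varphi(e)|\le c$ for all $e$, one can compute $p$ such that the words of $\varphi^p$ on each ring contain $O(c^2)$ distinct letters.*

*Proof.* Let $\hat v$ be the face inside the ring of $v$. Since $G_0$ is 2-connected, each face $F$ incident to $v$ has a single corner at $v$. Fix one ring edge $\hat vF$ in each corner. At most two edges of each ring are not fixed, because at most two trees were attached to $v$.

Let $A$ be a nonempty set of vertices of $G_0$. Some $v\in A$ has at most 12 objects in total of the following two kinds:

- faces at $v$ that contain at least three vertices of $A$;
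- vertices $u\in A$ such that some face meets $A$ exactly in $\{u,v\}$.

Indeed, suppose the faces of the first kind have $I$ incidences with $A$. Their incidence graph is planar and bipartite, so $I\le2(|A|+I/3)$, which gives $I\le6|A|$. The pairs of the second kind form a simple planar graph, whose degree sum is at most $6|A|$.

Starting from $A=V(G_0)$, repeatedly remove such a vertex. Set $p(\hat v)=1$ for all $v$. For a face $F$ whose last removed vertex is $u$, set $p(F)=\varphi(F\hat u)$, using the fixed edge. The new word of an edge $\hat vF$ is then the old word of the walk $\hat vF\hat u$. It has length at most $2c$.

Consider the moment when $v$ is removed. Faces containing no other vertex of $A$ give the word $1$ on their fixed edges. Faces of the first kind give at most 12 words.

For a vertex $u$ of the second kind, consider the paths $\hat vF\hat u$, where $F\ne o$ meets $A$ exactly in $\{u,v\}$. They are internally disjoint and avoid $o$. The bounded regions between consecutive paths all lie inside one 4-cycle. Each sink of $Y$ inside this cycle has its curve crossing the cycle, so there are at most $4c$ such sinks. Consecutive paths have equal words unless the region between them contains such a sink. Including $F=o$, we get at most $4c+2$ words for $u$.

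The ring therefore carries $O(c)$ distinct words, each of length at most $2c$. ∎

**Lemma 11 (Routing).** *One can route $|Y|/r^{O(1)}$ demands in $G_0$ in polynomial time.*

*Proof.* Apply Lemmas 7–10 and draw the curves $\gamma_i$. For each vertex $v$ of $G_0$, let $N_v$ be a disk closely surrounding its ring and attached trees. These disks are disjoint. A curve that meets $N_v$ reaches a ring vertex and continues along a ring edge. Hence each disk meets at most $b$ curves, for some $b$ with $2\le b\preceq1$.

Say that two curves conflict if they meet a common disk, and fix such a disk for each conflicting pair. Sample each curve independently with probability $1/b$. A given pair is sampled, while no other curve meeting its disk is, with probability at least $1/(3b^2)$. In that event, join the two curves by an arc in the disk whose interior avoids them.

Contracting the sampled curves gives a simple planar graph, with at most $3|Y|/b$ edges in expectation. So there are at most $9b|Y|$ conflicting pairs. The greedy algorithm finds $\Omega(|Y|/b)$ curves without conflicts. Each of them gives a walk in $G_0$ between its terminals, and these walks are vertex-disjoint. ∎

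## 4 Relating Demand Selection to Outerstring Graphs

We now prove the Selection property. Fix a group with outer level $\ell^*$, and a subset $X$ routed in $G$ by disjoint paths $P_i$. We show that a large part of $X$ has a regular form. We then describe that form using polynomially many candidates and optimize over them.

**Lemma 12.** *Each edge $e\in T$ with $\mu(e)\le\ell$ separates at most $4D^\ell$ demands of $X$. Moreover, $X$ has a subset $X_1$ of size at least $|X|/4^{h+1}$ in which, for every $\ell$, each demand is inverted with at most $28D^\ell$ demands of its level-$\ell$ class.*

*Proof.* The path of a separated demand crosses the fundamental cycle of $e$. By Lemma 3, at most $3D^\ell+1$ paths do so.

Let $\tau_i$ be the path of $T^*$ from $f(t_i)$ to $o$. Close $P_i$ by an arc that follows $\tau_i$ and the two stubs, within a thin disk around $T^*$ and the stubs. Two such arcs cross an odd number of times exactly when their ends interleave. Two closed curves cross an even number of times. Writing $\mathrm{cr}$ for the number of crossings, we get
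$$i\text{ and }j\text{ are inverted}\iff\mathrm{cr}(P_i,\tau_j)+\mathrm{cr}(P_j,\tau_i)\text{ is odd}. \tag{4}$$

Fix $\ell$. We define an initial part $\beta_i$ of $\tau_i$, its *tail*, that is crossed by at most $7D^\ell$ of the paths.

**Case 1 ($\ell<\ell^*$):** Let $\beta_i$ be the part of $\tau_i$ in the level-$\ell$ zone of $t_i$. Lemma 3 gives the bound $3D^\ell$.

**Case 2 ($\ell\ge\ell^*$):** Let $\beta_i=\tau_i$. Some edge between $e_0$ and $t_i$ has its fundamental cycle $C$ in the outer level-$\ell$ zone. This cycle separates $t_i$ from all sources of the group, so $\tau_i$ meets $C$. A path crossing $\tau_i$ before its first vertex on $C$ must cross $C$, and at most $4D^\ell$ paths do. The rest of $\tau_i$ lies in the outer zone and is crossed by at most $3D^\ell$ paths.

In both cases, the remainder $\tau_i\setminus\beta_i$ is the same for all demands of a class. Split each class by the parity of the number of crossings of $P_i$ with this remainder, and keep the larger part. By (4), if two kept demands of the class are inverted, the path of one crosses the tail of the other. So the average number of inversions per kept demand, within its class, is at most $14D^\ell$. At least half of these demands have at most $28D^\ell$ inversions. Keep those, and repeat for each level. ∎

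Number the demands of the entire group from $0$ in each of the two orders. This identifies a demand with the point (source rank, sink rank). A *scheme* chooses, for each level $\ell$, a power of two that is at most $2n$, and declares the level *light* or *exclusive*. The *level-$\ell$ windows* are the dyadic intervals of source ranks of the chosen length. There are $(\log n)^{O(h)}$ schemes.

**Lemma 13.** *There are a scheme and a set $X_2\subseteq X_1$ with $|X_1|\preceq|X_2|$ such that, for every $\ell$:*

- *the demands of $X_2$ in any level-$\ell$ class lie in one level-$\ell$ window;*
- *if $\ell$ is light, each level-$\ell$ window contains at most $1440D^\ell$ demands of $X_2$;*
- *if $\ell$ is exclusive, each level-$\ell$ window contains demands of $X_2$ from at most one level-$\ell$ class.*

*Proof.* The conditions pass to subsets, so it suffices to enforce them for one level while losing a factor $O(\log^3n)$. For $\ell\ge\ell^*$, use one exclusive window containing all ranks.

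Let $\ell<\ell^*$, and restrict the classes to the current demands. Losing a factor $O(\log n)$, assume that all nonempty classes have sizes in $[m,2m)$, where $m$ is a power of two. Let $N$ be the number of remaining demands, and put $S=720(m+D^\ell)$. The *span* of a set is the smallest interval of source ranks containing it. A span is *short* if it contains at most $S$ of the $N$ demands.

We claim that at least half of the classes have a subset of size at least $m/10$ with a short span. For $m\le4$, single demands suffice. Otherwise let $u=\lfloor m/5\rfloor\ge m/10$, and take from each class five successive runs of $u$ demands in the source order. Suppose the claim fails. Then in at least half of the classes, neither the second nor the fourth run has a short span. In each such class, form $u$ disjoint triples, each using the first, third and fifth runs. This gives $M\ge N/40$ triples.

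Two triples conflict if they lie in the same class, or if a path of one crosses a tail of the other. Each tail is crossed by at most $3D^\ell$ paths, so the average conflict degree is at most $u-1+18D^\ell$. By Turán's theorem, there are $k\ge M/(18(m+D^\ell))\ge N/S$ triples with no conflicts.

The paths, sink stubs and tails of one triple form a connected set. These $k$ sets are disjoint. They avoid $o$ and the interiors of the source stubs, because their zones are not outer. Hence the triples do not interleave in the source order.

Each triple has two *gaps*, the open intervals between its consecutive sources. If a gap contains a source of another of the $k$ triples, it contains that whole triple. Charge such a gap to the triple that owns its leftmost source. No triple is charged twice, because the source preceding it, among the $3k$ sources, determines the gap. So at least $k$ of the $2k$ gaps contain none of these sources, and these gaps are disjoint. Each contains the span of a second or fourth run, and thus more than $S$ demands. This gives more than $N$ demands, a contradiction. The claim follows.

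Keep the subsets given by the claim, which contain at least $N/40$ demands. If $m\le D^\ell$, declare the level light; here $S\le1440D^\ell$. Otherwise declare it exclusive. The short spans that meet a given one cover at most $3S$ demands, so there are at most $30S/m=O(1)$ of them. Losing a constant factor, keep subsets with pairwise disjoint spans.

In either case, partition each span into $O(\log n)$ dyadic intervals, and keep the one containing the most demands of its subset. Losing another factor $O(\log n)$, make all these intervals have the same length. They are the nonempty windows. ∎

**Finding Candidate Bundles:** Fix a scheme, and regard single demands as classes of level $-1$. A *box* is a product of a dyadic source interval and a dyadic sink interval. A *candidate* is a sequence of at most $2h+1$ triples (box, level, mode), where the mode is *free* or *ordered*, such that:

- each box contains a demand and lies in the preceding box;
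- the first level is $h$, and each later level equals the preceding one or is one less;
- a box of level $\ell\ge0$ has its sink interval in one level-$\ell$ class and its source interval in one level-$\ell$ window;
- a box of level $-1$ is a single demand and ends the sequence.

A candidate has the box, level and mode of its last triple. It is determined by one demand in its box, together with all the side lengths, levels and modes. Thus there are only $n(\log n)^{O(h)}$ candidates.

The candidates form a tree under the prefix order. The root is the empty sequence, which is free and has level $h+1$. A *head* is a candidate whose level is lower than that of its parent. A *tip* is a head of level $-1$.

Let $v$ be an ordered candidate of level $\ell$. Draw the source ranks and the sink ranks on two parallel lines. For each child of $v$, extend its sink interval to include all classes of level below $\ell$ that it meets. Extend its source interval likewise, using the exclusive windows of level below $\ell$. The two extended intervals determine a trapezoid attached to the lines. The intersection graph $O_v$ of these trapezoids is an outerstring graph, with their boundaries as the strings.

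We need distributions over independent sets of $O_v$, rather than one optimal set. The independent sets are left-to-right chains of trapezoids. Those of size at most $3r$ correspond to paths in an acyclic network with $3r$ layers. Their convex hull $\mathcal P_v$ is therefore a projection of a polynomial-size unit flow polytope. By flow decomposition, we can sample such a set with any given marginals in $\mathcal P_v$.

The remaining constraints are sets $Q$ of heads, each with a capacity $c(Q)$. A *claim* has capacity $1$. It consists of all level-$\ell$ heads in a given level-$\ell$ class, where $\ell\ge-1$, or in a given exclusive level-$\ell$ window.

Put $\Lambda=1440rh$. A *quota* of level $\ell$, where $0\le\ell\le h$, has capacity $\Lambda D^\ell$ and is one of the following sets:

- the tips in a light level-$\ell$ window;
- the tips descending from a free level-$\ell$ candidate;
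- the tips whose demands are separated by $e\in T'$, where $e$ is the only edge with $\mu\le\ell$ on the path from $e_0$ to $e$, both included.

Each claim or quota is an antichain of the candidate tree. A tip lies in $O(h)$ quotas, and its path to the root meets $O(h)$ claims.

**Lemma 14.** *For the scheme of Lemma 13, the candidate tree has a rooted subtree with at least $|X|/r^{O(1)}$ tips that respects all capacities. In this subtree, the children of each ordered candidate $v$ form an independent set of $O_v$ of size at most $3r$.*

*Proof.* Restrict all classes to $X_2$. We split $X_2$ recursively, starting at level $h$ and stopping at level $-1$. A set $U$ of level $\ell\ge0$ will be a union of consecutive level-$(\ell-1)$ classes within one level-$\ell$ class.

Each of these classes with more than $|U|/r$ demands becomes a child of level $\ell-1$. Pack the others greedily into consecutive children of level $\ell$ and size at most $|U|/r$. Any two consecutive children have more than $|U|/r$ demands together, so there are at most $3r$ children. Each step lowers the level or divides the size by at least $r$, so the depth is at most $2h$. Each nonempty level-$\ell$ class occurs exactly once as a set that starts level $\ell$ on its branch.

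Make $U$ free if $|U|\le\Lambda D^\ell$, and ordered otherwise. In an ordered set $U$, the source rank and the sink rank of a demand, both taken within $U$, differ by at most $28D^\ell$, by Lemma 12. Mark the first and last $28D^\ell$ demands of each child in the sink order. If a child occupies the sink ranks $[a,b]$ of $U$, its unmarked demands have source ranks in $[a,b]$. Hence unmarked demands of different children are not inverted.

At most $168rD^\ell\le|U|/(4h)$ demands are marked for $U$. Summing over the depths, at most half of $X_2$ is marked. Delete the marked demands.

Now process the sets from the top down, dropping empty ones. Partition the bounding rectangle of the current demands of $U$ into $O(\log^2n)$ boxes. Keep only the demands of $U$ in the box containing the most of them, and assign that box to $U$. The total loss is a factor $(\log n)^{O(h)}$. Classes and windows are intervals, so by Lemma 13 the resulting sequences are candidates. The capacities hold by the construction and by Lemmas 12 and 13.

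Finally, consider two children of an ordered set of level $\ell$. Their bounding rectangles are separated in both coordinates, in the same order. A class or window that meets both would therefore contain a demand of each. This is impossible for a class of level below $\ell$. By Lemma 13, it is also impossible for an exclusive window of level below $\ell$. So the trapezoids are disjoint. ∎

**Lemma 15 (Selection).** *A randomized polynomial-time algorithm finds an admissible set $Y$ with $|X|\preceq\mathbb E|Y|$.*

*Proof.* We run the following procedure for every scheme and return the largest result. Take a variable $\xi_v$ for each candidate. Maximize the sum of the variables of the tips, subject to these constraints:

- $\xi_{\mathrm{root}}=1$, and $0\le\xi_u\le\xi_v$ for each child $u$ of $v$;
- for each ordered $v$, the vector of the variables of its children lies in $\xi_v\mathcal P_v$;
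- for each candidate $v$ and each claim or quota $Q$,
$$\sum_{u\in Q\text{ in the subtree of }v}\xi_u\le c(Q)\,\xi_v. \tag{5}$$

This linear program has polynomial size. By Lemma 14, its value is at least $|X|/r^{O(1)}$ for some scheme.

Let $\eta=1/(Ch^2)$ for a large constant $C$. We choose candidates from the top down, starting with the root. A chosen candidate $v$ *proposes* each child $u$ with probability $\xi_u/\xi_v$. If $v$ is free, the proposals are made independently. If $v$ is ordered, they form a random independent set of $O_v$ of size at most $3r$. A proposed head is chosen with probability $\eta$, independently, and every other proposed candidate is chosen. Thus a tip $w$ is chosen with probability $\eta^{h+2}\xi_w$.

A chosen tip $w$ *survives* if every claim meeting its root path has only one chosen member, and every quota $Q$ containing $w$ has at most $rc(Q)$ chosen members. Let $Y$ be the set of demands of the surviving tips. These demands are distinct, because of the claims of level $-1$.

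Condition on $w$ being chosen. Let $v$ be one of its at most $2h+1$ proper ancestors, and let $v'$ be a child of $v$ off the path to $w$. Given that $v'$ is proposed, a head $u$ in its subtree is chosen with probability at most $\eta\xi_u/\xi_{v'}$. By (5), the expected number of chosen members of $Q$ that branch off at $v$ is at most $\eta c(Q)$ if $v$ is free. It is at most $3r\eta c(Q)$ if $v$ is ordered.

Suppose that $Q$ is a claim containing a head $u_0$ on the root path of $w$. Any other member $u$ of $Q$ branches off at a proper ancestor $v$ of $u_0$, whose level exceeds that of $u_0$. If $v$ is ordered, its children leading to $u$ and $u_0$ both meet the class or window of $Q$. Their trapezoids intersect, so they are never both proposed. Only free ancestors contribute, and $Q$ has another chosen member with probability at most $(2h+1)\eta$.

By Markov's inequality, a quota $Q$ containing $w$ has at least $rc(Q)$ other chosen members with probability at most $3(2h+1)\eta$. Only $O(h)$ claims and quotas are relevant to $w$. So, for large $C$, the tip survives with conditional probability at least $1/2$. Since $\eta^{-(h+2)}\preceq1$, the expected size of $Y$ is as required.

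It remains to check admissibility. Note that $(2h+1)r\Lambda\le r^3$ for large $n$.

For (A1), let $e\in T'$ have $\mu(e)\le\ell$; edges outside $T'$ separate no demand of the group. Take the first edge with $\mu\le\ell$ on the path from $e_0$ to $e$. It separates every demand that $e$ separates, and its quota gives the bound.

For (A2), surviving tips in one level-$\ell$ class have the same level-$\ell$ head. Their lowest common ancestor therefore has level at most $\ell$. If they are inverted, this ancestor must be free. The quotas of the free ancestors of a tip, of level at most $\ell$, bound its inversions within its class by $(2h+1)r\Lambda D^\ell$.

For (A3), the surviving tips of a level-$\ell$ class lie in the window of their common head. If the level is light, the quota of that window gives the bound. If it is exclusive, every surviving tip in the window has the same level-$\ell$ head, and so belongs to the same class. ∎

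## 5 Conclusion

For planar NDP with sources on one face, the upper and lower bounds now differ by a factor $O(\sqrt{\log\log n})$ in the exponent. This factor comes from the polylogarithmic loss at each level. Can that loss be made constant, giving the ratio $2^{O(\sqrt{\log n})}$? Can the algorithm be derandomized? Finally, can word flows improve the $\tilde O(n^{9/19})$ ratio when the sources may lie anywhere in a planar graph?
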